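\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ck}{\mathcal K}
\newcommand{\cp}{\mathcal P}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cs}{\mathcal S}
\newcommand{\ct}{\mathcal T}
\newcommand{\cv}{\mathcal V}
\newcommand{\cw}{\mathcal W}
\newcommand{\cy}{\mathcal Y}
\newcommand{\cz}{\mathcal Z}
\newcommand{\ff}{\mathfrak F}
\newcommand{\yon}{\mathsf y}
\newcommand{\Ab}{\mathbf{Ab}}
\newcommand{\QZ}{\mathbb Q/\mathbb Z}
\DeclareMathOperator{\Coloc}{Coloc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\dom}{dom}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
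\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}
\title[Special adjoint functor theorems]{Special adjoint functor theorems in homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Brown representability for covariant functors on any triangulated category with products, coproducts, and a cogenerator into which non-zero morphisms are detected by a set of objects. Every product-preserving exact functor out of such a category therefore has a left adjoint. With no set-theoretic assumptions, this applies to the derived category of every Grothendieck category and to the $E$-local spectra for every homology theory $E$. Given arbitrarily large strongly compact cardinals, we show that a well generated triangulated category satisfies covariant Brown representability if and only if it has a cogenerator, and that cogenerators exist in all $\aleph_n$-presentable stable $\infty$-categories with $n<\omega$ and in all accessible stable localisations of spectra. Under the same assumption we prove the special adjoint functor theorem for presentable $\infty$-categories, stable or not.
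\end{abstract}

\maketitle

\section{Introduction}

Freyd's special adjoint functor theorem \cite[V.8]{CWM} provides a left adjoint to a functor $U\colon\cb\to\ca$ between locally small categories whenever
\begin{itemize}
\item $\cb$ is complete and well-powered and has a cogenerating set, and
\item $U$ preserves limits.
\end{itemize}
Its appeal is that no condition of size is placed on $U$. The general theorem, in which $U$ must satisfy the solution set condition, has homotopical forms due to Nguyen, Raptis and Schrade \cite{NRS} for $\infty$-categories, and to Bourke, Lack and Vok\v r\'inek \cite{BLV} for categories enriched in a monoidal model category. In Lurie's theorem for presentable $\infty$-categories \cite[5.5.2.9]{HTT} the solution sets appear as the accessibility of $U$. They can be dispensed with if every object is a single limit of objects from a fixed set \cite{NRS}, but this asks much more than a cogenerator. The aim of this paper is to supply homotopical forms of the special theorem.

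For stable homotopy theories the problem is familiar under another name. A triangulated category $\ct$ satisfies \emph{covariant Brown representability}, or Brown representability for the dual, if each product-preserving homological functor $\ct\to\Ab$ is representable. The contravariant analogue holds in every well generated category \cite{NeemanBook}. The covariant statement was proved by Neeman for compactly generated categories \cite{NeemanDual}, by Krause for categories with symmetric generators \cite{KrauseBrown}, and by Modoi for certain homotopy categories of complexes \cite{Modoi13,Modoi15} and for derived categories of Grothendieck categories whose products have finite cohomological dimension \cite{Modoi16}. Neeman's book left open what happens for $\alpha$-compactly generated categories with $\alpha>\aleph_0$; see the introductions to \cite{Modoi15,MR} for this problem. For instance, one would like to take for $\ct$
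\begin{itemize}
\item the derived category of an arbitrary Grothendieck category;
\item the category of $E$-local spectra, for an arbitrary spectrum $E$;
\item the homotopy category of an $\aleph_1$-presentable stable $\infty$-category.
\end{itemize}
The first two have an evident cogenerator, but the Adams resolutions that it defines need not converge. In the third there is no evident cogenerator.

Call an object $Y$ \emph{testable} if there is a set of objects $P$ such that each non-zero $X\to Y$ remains non-zero on some $P\to X$. The main result, Theorem~\ref{thm:main}, is that a triangulated category with products, coproducts and a testable cogenerator satisfies covariant Brown representability. It needs no model and no large cardinals, and it covers the first two examples.

The remaining results assume that there are arbitrarily large strongly compact cardinals; we do not know whether they hold without this assumption. Theorem~\ref{thm:criterion} says that a well generated category then satisfies covariant Brown representability \emph{if and only if} it has a cogenerator. Theorem~\ref{thm:cogenerator} constructs cogenerators. It gives a positive answer to Neeman's problem for every $\aleph_n$-presentable stable $\infty$-category with $n<\omega$, and for every quotient of spectra by a set of objects. It follows that under Vop\v enka's principle every colocalising subcategory of spectra is singly generated, which was left open by Casacuberta, Guti\'errez and Rosick\'y \cite{CGR}, and that every localising subcategory is a cohomological Bousfield class. Finally, Theorem~\ref{thm:unstable} drops stability: any limit-preserving functor from a presentable $\infty$-category with a cogenerating set to a locally small $\infty$-category has a left adjoint.

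The paper is arranged as follows. Section~\ref{sect:setting} fixes the setting and four running examples. The next three sections find replacements for the three steps of the classical proof.
\begin{itemize}
\item Classically, one cuts down a product of cogenerators by intersecting subobjects, and well-poweredness makes the process stop. In homotopy theory the subobjects become fibres, which may grow without bound. \emph{In Section~\ref{sect:persistent} we run the stopping argument on the sets of morphisms which factor through these fibres.}
\item Next one embeds each object in a product of cogenerators. \emph{In Section~\ref{sect:building} we show instead that each object can be built from the cogenerator using products and triangles.}
\item Lastly, the smallest subobject turns out to be the representing object. \emph{In Section~\ref{sect:main} we reach the representing object from the other side, as a homotopy colimit whose size is bounded in advance.}
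\end{itemize}
Sections~\ref{sect:compact}--\ref{sect:unstable} contain the three theorems which use large cardinals. In Section~\ref{sect:applications} we return to the examples, and also remove the solution set condition from the theorem of \cite{BLV} for dg-categories of injective resolutions.

\section{The setting}\label{sect:setting}

We work in G\"odel--Bernays set theory with global choice, which is conservative over ZFC. All categories are locally small, and subcategories are full and replete.

Let $\ct$ be a triangulated category with small products and coproducts. Products of triangles are triangles \cite[1.2.1]{NeemanBook}. In a triangle $K\to X\to Z\to K[1]$ we call $K\to X$ the \emph{fibre} of $X\to Z$, and $X\to Z$, or just $Z$, the \emph{cone} of $K\to X$. If $Q$ is the homotopy colimit of a sequence $P_0\to P_1\to\cdots$, there is the Milnor exact sequence
\begin{equation}\label{eq:milnor}
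0\to{\lim}^1\,\ct(P_n,Z[-1])\to\ct(Q,Z)\to\lim\ct(P_n,Z)\to0 .
\end{equation}

A triangulated subcategory is \emph{colocalising} if it is closed under products, and \emph{localising} if it is closed under coproducts. For a set $\cy$ of objects and a regular cardinal $\lambda$, let $\Coloc_\lambda(\cy)$ be the least triangulated subcategory which contains $\cy$ and is closed under products of fewer than $\lambda$ objects. It is essentially small, being built in $\lambda$ steps each of which adds a set of isomorphism classes. The union over all $\lambda$ is the least colocalising subcategory $\Coloc(\cy)$ containing $\cy$.

\subsection{Testable cogenerators}

An object $Y$ is a \emph{cogenerator} if $X=0$ whenever $\ct(X,Y[n])=0$ for all $n$. Since $\ct$ has products, nothing would be gained by allowing a set of cogenerators. A morphism $u$ is \emph{$\cy$-null} if $\ct(u,Y)=0$ for all $Y\in\cy$, and is a \emph{$\cp$-ghost} if $\ct(P,u)=0$ for all $P\in\cp$.

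\begin{definition}
A set $\cp$ of objects \emph{tests} $Y$ if for each non-zero $g\colon X\to Y$ there are $P\in\cp$ and $p\colon P\to X$ with $gp\neq0$. If there is such a set, then $Y$ is \emph{testable}.
\end{definition}

\begin{remark}
The set $\cp$ tests every member of $\cy$ just when every $\cp$-ghost is $\cy$-null. Krause's symmetric generators \cite{KrauseBrown} are generating sets $\cp$ whose ghosts are \emph{exactly} the $\cy$-null morphisms for some set $\cy$. This makes the $\cy$-null morphisms closed under products, which his proof needs. We shall use only the one inclusion.
\end{remark}

\begin{example}\label{ex:compact}
Let $\ct$ be compactly generated. For each compact $C$ there is an object $I_C$ with $\ct(X,I_C)\cong\Hom(\ct(C,X),\QZ)$. If $g\colon X\to I_C$ corresponds to a character which is non-zero on $p\colon C\to X$, then $gp\ne0$. So the product of the $I_C$ is a cogenerator tested by the compact objects. In general, the objects tested by the compact objects are the pure-injectives of \cite{KrauseSmashing}.
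\end{example}

\begin{example}\label{ex:derived}
Let $\ca$ be a Grothendieck category, with generator $P$ and injective cogenerator $I$. The derived category $D(\ca)$ is locally small and has products and coproducts \cite{AJS}. Morphisms $X\to I$ in $D(\ca)$ correspond to morphisms $H^0X\to I$ in $\ca$, so $I$ is a cogenerator. It is tested by $\{P\}$, because $H^0X$ is covered by the morphisms from $P$ to the $0$-cycles of $X$.
\end{example}

\begin{example}\label{ex:local}
Let $E$ be a spectrum and $\ct$ the homotopy category of $E$-local spectra, with reflection $L_E$ \cite{Bousfield}. The Brown--Comenetz dual $IE$, for which $[X,IE]\cong\Hom(E_0X,\QZ)$, is $E$-local and is a cogenerator of $\ct$. It is tested by the $L_EF$ with $F$ finite, since every class in $E_0X$ comes from a finite spectrum.
\end{example}

\subsection{Well generated categories}

Recall that $\ct$ is \emph{well generated} if it is $\mu$-compactly generated for some regular $\mu$. Such a category has products and satisfies contravariant Brown representability. Write $\ct^\kappa$ for its subcategory of $\kappa$-compact objects. We use the following facts, valid for regular $\kappa\geq\mu$.
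\begin{enumerate}[(W1)]
\item $\ct^\kappa$ is essentially small, and is the least thick subcategory which contains $\ct^\mu$ and is closed under coproducts of fewer than $\kappa$ objects. Each object lies in some $\ct^\kappa$. See \cite[4.4.5 and 8.4.2]{NeemanBook}.
\item The restricted Yoneda functor $\yon_\kappa$, from $\ct$ to the abelian category of functors $(\ct^\kappa)^{\mathrm{op}}\to\Ab$ which preserve products of fewer than $\kappa$ objects, preserves coproducts. Any coproduct-preserving homological functor from $\ct$ to a Grothendieck category is the composite of $\yon_\kappa$ and an exact functor. See \cite[6.8 and 6.10]{KrauseLoc}.
\item Let $\ck$ be the localising subcategory generated by a set of $\mu$-compact objects. Its right orthogonal $\ck^\perp\simeq\ct/\ck$ is well generated and reflective, and the reflection has kernel $\ck$. Any morphism from a $\kappa$-compact object to an object of $\ck$ factors through a $\kappa$-compact object of $\ck$. See \cite[7.2]{KrauseLoc}.
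\end{enumerate}

\begin{example}\label{ex:homology}
Let $\ct$ be $\mu$-compactly generated, and let $E\colon\ct\to\ca$ be a coproduct-preserving homological functor to a Grothendieck category. Suppose that $X=0$ whenever $E(X[n])=0$ for all $n$. If $I$ is an injective cogenerator of $\ca$, then $\ca(E-,I)$ is represented by a cogenerator of $\ct$, and this is tested by $\ct^\mu$. Indeed the morphism $\coprod C\to X$, where the coproduct is over all $C\to X$ with $C$ in a skeleton of $\ct^\mu$, is sent to an epimorphism by $\yon_\mu$, and so also by $E$.
\end{example}

\section{Small factorisations and persistent morphisms}\label{sect:persistent}

We need two lemmas. The first converts testability into a solution set condition on $\ct$ itself.

\begin{lemma}\label{lem:small}
Let $\cp$ test every member of $\cy$. For each object $F$ there is a set $\cw(F)$ of morphisms with domain $F$ with the following property. Each $u\colon F\to X$ can be written as $u=u'w$ with $w\in\cw(F)$, in such a way that any $f\colon F\to Y$ with $Y\in\cy$ which factors through $w$ also factors through $u$. In particular, $w$ is $\cy$-null if $u$ is.
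\end{lemma}

\begin{proof}
For each set $A$ of morphisms $a\colon P_a\to F$ with $P_a\in\cp$, choose a cone $w_A$ of $\coprod_{a\in A}P_a\to F$. Let $\cw(F)$ consist of the $w_A$. Given $u$, take for $A$ the set of all such $a$ with $ua=0$. Then $u$ factors through $w_A$.

Suppose that $f$ factors through $w_A$, and let $k\colon K\to F$ be the fibre of $u$. For each $p\colon P\to K$ with $P\in\cp$ we have $kp\in A$, and so $fkp=0$. As $\cp$ tests $Y$, it follows that $fk=0$. Thus $f$ factors through $u$.
\end{proof}

The second lemma takes the place of well-poweredness, and makes sense in any category.

\begin{definition}
A \emph{filter} on an object $G$ is a non-empty class $\ff$ of morphisms with codomain $G$ such that, given any set of members of $\ff$, some member of $\ff$ factors through all of them. A morphism $x\colon P\to G$ is \emph{persistent} if it factors through every member of $\ff$.
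\end{definition}

\begin{lemma}\label{lem:filter}
Let $\ff$ be a filter on $G$, and $M$ a set of morphisms with codomain $G$.
\begin{enumerate}[(i)]
\item There is an $r\in\ff$ such that each element of $M$ which factors through $r$ is persistent.
\item If for each $r\in\ff$ some element of $M$ factors through $r$, then $M$ has a persistent element.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $x\in M$ which is not persistent, choose an $r_x\in\ff$ through which it does not factor. Any $r\in\ff$ which factors through all the $r_x$ is as in (i). Part (ii) follows.
\end{proof}

\begin{example}\label{ex:filterD}
Let $\cd\subseteq\ct$ be colocalising. The morphisms into $G$ whose cones lie in $\cd$ form a filter. For if the $r_i$ have cones $f_i\colon G\to Z_i$, then the fibre of $(f_i)\colon G\to\prod Z_i$ factors through every $r_i$.
\end{example}

\begin{example}\label{ex:filterH}
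Let $H\colon\ct\to\Ab$ be homological and product-preserving, and abbreviate $H(f)(h)$ to $f\cdot h$. For $h\in H(G)$, the morphisms $r$ into $G$ with $h$ in the image of $H(r)$ form a filter. The construction is the same: if $f_i\cdot h=0$ for all $i$, then $(f_i)\cdot h=0$, and so $h$ lifts to the fibre of $(f_i)$.
\end{example}

\section{Building objects from a cogenerator}\label{sect:building}

In this section and the next, $\ct$ has a testable cogenerator and $\cy$ is the set of its shifts. We fix a set $\cp$, closed under shifts, which tests each member of $\cy$, and sets $\cw(F)$ as in Lemma~\ref{lem:small}. Notice that $\cp$ generates $\ct$: a non-zero object has a non-zero morphism to some member of $\cy$, and hence one from some member of $\cp$.

Put $\cd=\Coloc(\cy)$, and give each object the filter of Example~\ref{ex:filterD}. By the octahedral axiom, the morphisms with cone in $\cd$ have the 2-out-of-3 property.

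\begin{proposition}\label{prop:zero}
For these filters, every persistent morphism $x\colon P\to X$ is zero.
\end{proposition}

\begin{proof}
We first show that $x=x'w$ with $w$ a $\cy$-null morphism and $x'$ persistent. Let $M$ be the set of those $x'$ for which $x=x'w$ for some $\cy$-null $w\in\cw(P)$.

Let $r\colon X_1\to X$ be in the filter, and let $s\colon X_2\to X_1$ be the fibre of $X_1\to\prod Y$, where the product is over all morphisms $X_1\to Y$ with $Y\in\cy$. Then $s$ is $\cy$-null and $rs$ is in the filter, so $x=rst$ for some $t$. By Lemma~\ref{lem:small} we have $st=u'w$ for some $\cy$-null $w\in\cw(P)$. Thus $ru'$ is an element of $M$ which factors through $r$. By Lemma~\ref{lem:filter}, $M$ has a persistent element.

Iterating, we obtain $\cy$-null morphisms $P=P_0\to P_1\to\cdots$ and compatible morphisms $P_n\to X$ extending $x$. By \eqref{eq:milnor}, $x$ factors through the homotopy colimit $Q$. For $Y\in\cy$ the tower $\ct(P_n,Y)$ has zero transition maps, so \eqref{eq:milnor} also gives $\ct(Q,Y)=0$. Hence $Q=0$.
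\end{proof}

\begin{theorem}\label{thm:building}
If $\ct$ has a testable cogenerator, then no proper colocalising subcategory contains it.
\end{theorem}

\begin{proof}
Let $X\in\ct$, and apply Lemma~\ref{lem:filter}(i) to the set of all morphisms from members of $\cp$ to $X$. By Proposition~\ref{prop:zero}, the result is a $\cp$-ghost with codomain $X$ and with cone in $\cd$. Repeating this gives a tower
\[ X=X_0\longleftarrow X_1\longleftarrow X_2\longleftarrow\cdots \]
of such morphisms. The composites $X_n\to X$ have cones in $\cd$, and so does their product $\rho\colon\prod_nX_n\to\prod_nX$.

Let $\tau$ be the shift endomorphism of $\prod_nX_n$ defined by the tower, and $\tau'$ that of $\prod_nX$ defined by the constant tower. Then
\[ \rho(1-\tau)=(1-\tau')\rho . \]
Since $\tau$ is a $\cp$-ghost and $\cp$ generates, $1-\tau$ is invertible. By 2-out-of-3, the cone of $1-\tau'$ lies in $\cd$. But $1-\tau'$ is a split epimorphism with kernel $X$, so its cone is $X[1]$.
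\end{proof}

\begin{remark}
Modoi's criterion for representability \cite{Modoi13} asks that every object be the homotopy limit of an $\omega$-tower whose layers are products of cogenerators. Here the layers are only known to lie in $\cd$, and may need transfinitely many steps of their own, as in the long localisation tower of Dror and Dwyer \cite{DD}. The proof gives no bound on the number of steps which is uniform in $X$. Representability therefore needs a further argument.
\end{remark}

\section{The special adjoint functor theorem in the stable case}\label{sect:main}

Fix a product-preserving homological functor $H\colon\ct\to\Ab$. We shall represent $H$ on $\cy$ by an object from a set $\cq$ which can be written down at once. Let $P_0$ be the coproduct which has one summand $P$ for each triple $(P,Y,y)$ with $P\in\cp$, $Y\in\cy$ and $y\in H(Y)$. Let $\cq$ consist of one homotopy colimit for each sequence
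\[ P_0\xrightarrow{\ w_0\ }P_1\xrightarrow{\ w_1\ }P_2\longrightarrow\cdots \qquad\text{with } w_n\in\cw(P_n). \]
It is essential in what follows that $\cq$ does not depend on the subcategory $\cs$.

\begin{lemma}\label{lem:section}
For each essentially small subcategory $\cs\subseteq\ct$ there are an object $G$, an element $h\in H(G)$ and a natural homomorphism $\sigma\colon H|_\cs\to\ct(G,-)|_\cs$ such that $\sigma(z)\cdot h=z$ for all $z$.
\end{lemma}

\begin{proof}
Let $G_0=\prod Z$, the product being over all $Z$ in a skeleton of $\cs$ and all $z\in H(Z)$, and let $h_0\in H(G_0)$ have components $z$. Each element of $H(Z)$ with $Z\in\cs$ then has the form $g\cdot h_0$. Let $r\colon G\to G_0$ be the fibre of the morphism whose components are all the $g\colon G_0\to Z$ with $Z$ in the skeleton and $g\cdot h_0=0$. Then $h_0=r\cdot h$ for some $h$. The formula $\sigma(g\cdot h_0)=gr$ is well defined, and has the required properties.
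\end{proof}

\begin{proposition}\label{prop:approx}
For each essentially small subcategory $\cs$ containing $\cy$ there are $Q\in\cq$ and a natural homomorphism $\theta\colon H|_\cs\to\ct(Q,-)|_\cs$ which is invertible at every $Y\in\cy$.
\end{proposition}

\begin{proof}
Take $G$, $h$ and $\sigma$ as in Lemma~\ref{lem:section}, and give $G$ the filter $\ff$ of Example~\ref{ex:filterH}. For $x\colon P\to G$ define $\theta_x\colon H|_\cs\to\ct(P,-)|_\cs$ by $\theta_x(z)=\sigma(z)x$.

\emph{Step 1: there is a persistent $x_0\colon P_0\to G$ with $\theta_{x_0}$ injective on $\cy$.}
Let $0\neq y\in H(Y)$ with $Y\in\cy$. If $r\in\ff$, say with $h=r\cdot h_1$, then $\sigma(y)r\cdot h_1=y$. So $\sigma(y)r\neq0$, and $\sigma(y)rp\ne0$ for some $p$ with domain in $\cp$. By Lemma~\ref{lem:filter}, there is a persistent $x_y\colon P_y\to G$ with $P_y\in\cp$ and $\sigma(y)x_y\neq0$. Let $x_0$ be $x_y$ on the summand indexed by $(P_y,Y,y)$, and zero on the other summands.

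\emph{Step 2: each persistent $x\colon P\to G$ can be written as $x'w$, with $x'$ persistent and $w\in\cw(P)$, in such a way that}
\begin{equation}\label{eq:improve}
\operatorname{im}\ct(w,Y)\subseteq\operatorname{im}\bigl(\theta_x\colon H(Y)\to\ct(P,Y)\bigr)\quad\text{for all }Y\in\cy.
\end{equation}
Let $M$ be the set of those $x'$ for which $x=x'w$ for some $w\in\cw(P)$ satisfying \eqref{eq:improve}. Let $r\colon G_1\to G$ be in $\ff$, with $h=r\cdot h_1$. Let $s\colon G_2\to G_1$ be the fibre of the morphism whose components are all the $g\colon G_1\to Y$ with $Y\in\cy$ and $g\cdot h_1=0$. Then $h_1$ lifts along $s$, so $rs\in\ff$ and $x=rst$ for some $t$.

Given any $g\colon G_1\to Y$, put $y=g\cdot h_1$. Then $(g-\sigma(y)r)\cdot h_1=0$, whence $gs=\sigma(y)rs$ and $gst=\theta_x(y)$. Thus every $P\to Y$ which factors through $st$ lies in the image of $\theta_x$. If we write $st=u'w$ as in Lemma~\ref{lem:small}, then $w$ satisfies \eqref{eq:improve}, and so $ru'\in M$. By Lemma~\ref{lem:filter}, $M$ has a persistent element.

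\emph{Step 3.}
Starting from $x_0$ and iterating Step 2, we obtain $w_n\colon P_n\to P_{n+1}$ in $\cw(P_n)$ and $x_n\colon P_n\to G$ with $x_n=x_{n+1}w_n$. Let $Q\in\cq$ be the homotopy colimit, choose $x\colon Q\to G$ restricting to the $x_n$, and put $\theta=\theta_x$.

For $Y\in\cy$, the $\theta_{x_n}$ map the constant tower $H(Y)$ into the tower $\ct(P_n,Y)$. They are injective since $\theta_{x_0}$ is, and by \eqref{eq:improve} the tower of cokernels has zero transition maps. So $H(Y)\to\lim\ct(P_n,Y)$ is invertible and $\lim^1\ct(P_n,Y)=0$. As $\cy$ is closed under shifts, \eqref{eq:milnor} shows that $\theta$ is invertible at $Y$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\ct$ be a triangulated category with products, coproducts and a testable cogenerator. Then every product-preserving homological functor $H\colon\ct\to\Ab$ is representable.
\end{theorem}

\begin{proof}
Since $\cq$ is a set, Theorem~\ref{thm:building} gives a regular $\lambda$ for which $\cs=\Coloc_\lambda(\cy)$ contains $\cq$. Take $Q$ and $\theta$ as in Proposition~\ref{prop:approx}. Consider the objects of $\cs$ at all of whose shifts $\theta$ is invertible. They form a triangulated subcategory by the five lemma, are closed under products of fewer than $\lambda$ objects, and include $\cy$. So $\theta$ is invertible on all of $\cs$, and in particular at $Q$.

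Let $q\in H(Q)$ satisfy $\theta(q)=1_Q$, and define $\eta\colon\ct(Q,-)\to H$ by $\eta(f)=f\cdot q$. On $\cs$ we have $\theta\eta(f)=f\theta(q)=f$ by naturality, so $\eta$ is invertible on $\cy$. Unlike $\theta$, the transformation $\eta$ is defined on the whole of $\ct$. The objects at all of whose shifts it is invertible form a colocalising subcategory containing $\cy$, and by Theorem~\ref{thm:building} this is $\ct$.
\end{proof}

\begin{corollary}\label{cor:adjoint}
Let $\ct$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(i)]
\item An exact functor from $\ct$ to a triangulated category has a left adjoint if and only if it preserves products.
\item If $\ct$ is the homotopy category of a complete stable $\infty$-category $\cc$, then a functor from $\cc$ to a locally small $\infty$-category has a left adjoint if and only if it preserves limits.
\end{enumerate}
\end{corollary}

\begin{proof}
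Call the functor $U$, and let $A$ be an object of its codomain. For (i), apply the theorem to $\Hom(A,U-)$. For (ii), the limit-preserving functor $F=\Map(A,U-)$ lifts to an exact functor into spectra \cite[1.4.2.23]{HA}, so $\pi_0F$ is homological and preserves products. A representing element gives a transformation $\Map(Q,-)\to F$ which is bijective on $\pi_0$ at every object. It is therefore an equivalence, since $\pi_nF(Z)\cong\pi_0F(Z[-n])$ and likewise for $\Map(Q,-)$. The converses are clear.
\end{proof}

\section{Strongly compact cardinals and testability}\label{sect:compact}

An uncountable regular cardinal $\kappa$ is \emph{strongly compact} if each proper $\kappa$-complete filter of subsets of a set extends to a $\kappa$-complete ultrafilter. Such a cardinal is inaccessible \cite{Kanamori}. We shall always say when we use the assumption
\begin{itemize}
\item[(SC)] there are arbitrarily large strongly compact cardinals.
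\end{itemize}
The next result shows that, under (SC), every object of a well generated category is testable. It is a triangulated counterpart of the fact that small modules are $\kappa$-pure-injective for strongly compact $\kappa$, for which see \cite{CS}.

\begin{proposition}\label{prop:testable}
Let $\ct$ be $\mu$-compactly generated, let $Y\in\ct$, and let $\kappa>\mu$ be a strongly compact cardinal with $|\ct(C,Y)|<\kappa$ for all $C\in\ct^\mu$. Then $\ct^\kappa$ tests $Y$.
\end{proposition}

\begin{proof}
We replace $\ct^\kappa$ by a skeleton. By (W1) and the inaccessibility of $\kappa$, we have $|\ct(C,Y)|<\kappa$ for all $C\in\ct^\kappa$. Put $F(X)=\Nat(\yon_\kappa X,\yon_\kappa Y)$. We must show that the canonical map $\ct(X,Y)\to F(X)$ is injective. It is bijective for $X\in\ct^\kappa$, and $F$ sends coproducts to products by (W2). If $F$ is cohomological, then the map is bijective for all $X$ by (W1).

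So let $X'\xrightarrow{i}X\xrightarrow{v}X''$ be part of a triangle, and let $\varphi\in F(X)$ restrict to zero on $X'$. To extend $\varphi$ to $X''$ is to choose $\psi(e)\in\ct(C,Y)$ for each $e\colon C\to X''$ with $C\in\ct^\kappa$, subject to the equations
\[ \psi(ea)=\psi(e)a \qquad\text{and}\qquad \psi(vd)=\varphi(d), \]
where $a\colon C'\to C$ lies in $\ct^\kappa$ and $d\colon C\to X$. (Additivity follows from naturality.)

We first solve any set $\Delta$ of fewer than $\kappa$ of these equations. Let $d_j\colon C_j\to X$ be the morphisms occurring in those of the second kind, and let $d\colon C=\coprod C_j\to X$ be their sum, with injections $\iota_j$. Enlarge $\Delta$ by the equations $\psi(vd\iota_j)=\psi(vd)\iota_j$ and $\psi(vd)=\varphi(d)$. Form the coproduct of the $\dom(e)$ over all unknowns $\psi(e)$ occurring in $\Delta$, with injections $\iota_e$. Let $C_0\in\ct^\kappa$ be the cone of the sum of the morphisms $\iota_{ea}-\iota_ea$, one for each equation of the first kind. We obtain $t_e\colon\dom(e)\to C_0$ and $e_0\colon C_0\to X''$ with $e_0t_e=e$, and with $t_{ea}=t_ea$ for each such equation.

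If $k$ is the fibre of $t_{vd}\colon C\to C_0$, then $vdk=0$. So $dk$ factors through $i$, and $\varphi(d)k=\varphi(dk)=0$. Hence $\varphi(d)=\psi_0t_{vd}$ for some $\psi_0\colon C_0\to Y$. Then $\psi_\Delta(e)=\psi_0t_e$ solves $\Delta$. We give the remaining unknowns the value $0$.

Now consider the set of all such $\Delta$. The subsets $\{\Delta:\gamma\in\Delta\}$, where $\gamma$ is a single equation, generate a proper $\kappa$-complete filter. Extend this to a $\kappa$-complete ultrafilter. For each $e$ the function $\Delta\mapsto\psi_\Delta(e)$ takes fewer than $\kappa$ values, so it has a constant value $\psi(e)$ on some member of the ultrafilter. Each equation involves at most two unknowns and holds for almost all $\psi_\Delta$, so it holds for $\psi$.
\end{proof}

\begin{theorem}\label{thm:criterion}
Assume \textup{(SC)}. For a well generated triangulated category $\ct$ the following are equivalent.
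\begin{enumerate}[(i)]
\item $\ct$ has a cogenerator.
\item $\ct=\Coloc(\{Y\})$ for some object $Y$.
\item $\ct$ satisfies covariant Brown representability.
\end{enumerate}
In this case the conclusions of Corollary~\ref{cor:adjoint} hold.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:testable} any cogenerator is testable. So (i) implies (ii), (iii) and the last assertion, by the results of Sections~\ref{sect:building} and~\ref{sect:main}. If (ii) holds and $\ct(X,Y[n])=0$ for all $n$, then $\ct(X,-)=0$; thus (ii) implies (i).

To see that (iii) implies (i), we use a device of Modoi and \v S\v tov\'i\v cek \cite{MS}. If there is no cogenerator, choose for each sufficiently large regular $\kappa$ an object $X_\kappa\neq0$ with $\ct(X_\kappa,-)$ vanishing on $\ct^\kappa$. For each $Z$, only a set of the groups $\ct(X_\kappa,Z)$ are non-zero. So $\prod_\kappa\ct(X_\kappa,-)$ defines a product-preserving homological functor. If $Q$ represented it, then each $X_\kappa$ would be a retract of $Q$. This is impossible once $Q\in\ct^\kappa$.
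\end{proof}

\section{Phantom maps and the existence of cogenerators}\label{sect:cogenerators}

Let $\cc$ be a compactly generated triangulated category, and let $\ck$ be the localising subcategory generated by a set of $\mu$-compact objects, where $\mu$ is regular and uncountable. Write $L$ for the reflection onto $\ck^\perp$. We call the objects of $\ck^\perp$ \emph{local}, and the morphisms with cone in $\ck$ the \emph{$L$-equivalences}. A \emph{phantom} is a ghost with respect to the compact objects of $\cc$.

The cogenerators $I_C$ of Example~\ref{ex:compact} are usually not local. We shall show that a morphism which is null for the localisation of a suitable product of them is nevertheless a phantom, up to $L$-equivalence. We then use the following known nilpotence property; compare \cite{Christensen}.

\begin{lemma}\label{lem:nilpotent}
Let $n<\omega$. Suppose that $W$ is $\aleph_{n+1}$-compact, or that the compact objects of $\cc$ have a skeleton with at most $\aleph_n$ morphisms. Then any composite of $n+2$ phantoms with domain $W$ is zero.
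\end{lemma}

\begin{proof}
Write $\yon=\yon_{\aleph_0}$. The module $\yon W$ is flat. In the first case it has a presentation with at most $\aleph_n$ generators and relations. This follows from (W1), since the module category is locally coherent and such modules are therefore closed under kernels, cokernels, extensions and coproducts of size $\aleph_n$. A flat module over a small additive category has projective dimension at most $n+1$ if it has such a presentation, or if the category has at most $\aleph_n$ morphisms \cite{Simson}.

Put $W_0=W$, and let $W_i\to W_{i+1}$ be the cone of the sum of all morphisms into $W_i$ from a skeleton of the compact objects. Up to shift, $\yon W_{i+1}$ is a syzygy of $\yon W_i$. So $\yon W_{n+1}$ is projective, and $W_{n+1}$ is a retract of a coproduct of compact objects. Any phantom out of $W_{n+1}$ is thus zero. Any phantom out of $W_i$ factors through $W_{i+1}$, so any composite of $n+1$ phantoms out of $W$ factors through $W_{n+1}$. The result follows.
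\end{proof}

\begin{lemma}\label{lem:phantom}
\leavevmode
\begin{enumerate}[(i)]
\item Let $\nu\geq\mu$ be regular, let $u\colon W\to V$ have $\nu$-compact domain, and let $s\colon V'\to V$ be an $L$-equivalence. There are an $L$-equivalence $s'\colon W'\to W$ with $\nu$-compact domain and a morphism $u'\colon W'\to V'$ such that $su'=us'$.
\item For each $W$ there is a local object $Y(W)$ with the following property: if $u\colon W\to V$ is $Y(W)$-null, then $us$ is a phantom for some $L$-equivalence $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (W3), the composite of $u$ with the cone of $s$ factors through a morphism $W\to K$ with $K\in\ck\cap\cc^\nu$. Let $s'$ be the fibre of that morphism.

(ii) Let $I=\prod I_C$, the product being over all $a\colon C\to W$ with $C$ in a skeleton of the compact objects, and put $Y(W)=LI$. Given $u$, choose for each $a$ with $ua\ne0$ a morphism $V\to I_C$ which is non-zero on $ua$, and choose zero for the other $a$. These define $j\colon V\to I$ such that $jua=0$ implies $ua=0$. If $u$ is $LI$-null, then $ju$ factors through the fibre $K\in\ck$ of $I\to LI$, say by $m\colon W\to K$. The fibre $s$ of $m$ is an $L$-equivalence with $jus=0$. For any $b$ from a compact object to the domain of $s$, taking $a=sb$ gives $usb=0$.
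\end{proof}

\begin{theorem}\label{thm:cogenerator}
Assume \textup{(SC)}. Let $\cc$ be compactly generated, and let $\ck$ be a localising subcategory generated by a set. Suppose that, for some $n<\omega$, either
\begin{enumerate}[(a)]
\item $\ck$ is generated by $\aleph_{n+1}$-compact objects, or
\item the compact objects of $\cc$ have a skeleton with at most $\aleph_n$ morphisms.
\end{enumerate}
Then $\cc/\ck$ has a cogenerator, and so satisfies covariant Brown representability.
\end{theorem}

\begin{proof}
In case (a) take $\mu=\aleph_{n+1}$. Put $m=n+2$. In both cases, any composite of $m$ phantoms with $\mu$-compact domain is zero by Lemma~\ref{lem:nilpotent}.

We define regular cardinals $\mu=\nu_0\le\dots\le\nu_m$ and local objects $Y_0,\dots,Y_{m-1}$. Given $\nu_i$, let $Y_i$ be the product of the $Y(W)$ over a skeleton of $\cc^{\nu_i}$. By Proposition~\ref{prop:testable}, $Y_i$ is testable in $\cc$. Choose $\nu_{i+1}$ so that, for all $W$ in this skeleton, the morphisms in the set $\cw(W)$ given by Lemma~\ref{lem:small} for $\{Y_i\}$ have $\nu_{i+1}$-compact codomains.

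We claim that $\prod Y_i$ is a cogenerator of $\ck^\perp$. Let $X$ be local with $\cc(X,Y_i)=0$ for all $i$. It suffices to show that each $x\colon W_0\to X$ with $W_0$ compact is zero. Every morphism into $X$ is $Y_i$-null, so repeated use of Lemma~\ref{lem:small} factors $x$ as
\[ W_0\xrightarrow{\ w_0\ }W_1\longrightarrow\cdots\xrightarrow{\ w_{m-1}\ }W_m\longrightarrow X, \]
where $W_i$ is $\nu_i$-compact and $w_i$ is $Y_i$-null.

By descending induction we construct $L$-equivalences $s_i\colon V_i\to W_i$ and phantoms $v_i\colon V_i\to V_{i+1}$ with $s_{i+1}v_i=w_is_i$. Let $s_m$ be the identity. Given $s_{i+1}$, Lemma~\ref{lem:phantom}(i) provides an $L$-equivalence $s'\colon W'\to W_i$ with $W'\in\cc^{\nu_i}$, and $u'\colon W'\to V_{i+1}$ with $s_{i+1}u'=w_is'$. As $Y_i$ is local, every $V_{i+1}\to Y_i$ factors through $s_{i+1}$. So $u'$ is $Y_i$-null, and hence $Y(W')$-null. By Lemma~\ref{lem:phantom}(ii) there is an $L$-equivalence $s\colon V_i\to W'$ for which $v_i=u's$ is a phantom. Put $s_i=s's$.

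Finally, Lemma~\ref{lem:phantom}(i), applied to $1_{W_0}$ and $s_0$, gives $b\colon W''\to V_0$ with $W''\in\cc^\mu$ and $s_0b$ an $L$-equivalence. Then
\[ w_{m-1}\cdots w_0\,s_0b=v_{m-1}\cdots v_0\,b=0, \]
so $xs_0b=0$. Since $X$ is local, $x=0$. The last assertion follows from Theorem~\ref{thm:criterion} and (W3).
\end{proof}

\section{The special adjoint functor theorem in the unstable case}\label{sect:unstable}

We now adapt the argument of Section~\ref{sect:main} to a presentable $\infty$-category $\cc$. A set $\cy$ of objects is \emph{cogenerating} if the functors $\Map(-,Y)$ with $Y\in\cy$ jointly reflect equivalences. Call a space \emph{$\kappa$-small} if its set of components and all its homotopy groups have cardinality less than $\kappa$. The following lemma plays the part of Proposition~\ref{prop:testable}.

\begin{lemma}\label{lem:nonempty}
If $\kappa$ is strongly compact, then any inverse system $(A_j)$ of non-empty $\kappa$-small spaces, indexed by a $\kappa$-directed poset $J$, has non-empty homotopy limit.
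\end{lemma}

\begin{proof}
Take the system to be a strict diagram of Kan complexes, and choose a $\kappa$-complete ultrafilter on $J$ containing the sets $\{i:i\geq j\}$. Homotopy sets and groups commute with ultrapowers, and a set of cardinality less than $\kappa$ is its own ultrapower. So the diagonals $A_j\to A_j^*$ into the ultrapowers form a natural weak equivalence. Choose a vertex $a_i$ in each $A_i$. The images in $A_j$ of the $a_i$ with $i\geq j$ define a vertex of $A_j^*$, and these vertices are strictly compatible as $j$ varies.
\end{proof}

Fix a limit-preserving functor $H$ from $\cc$ to spaces. For a small subcategory $\cs$, let $G_\cs$ be the limit of the inclusion $\cs\to\cc$ weighted by $H|_\cs$. Thus morphisms $x\colon P\to G_\cs$ correspond to transformations $\theta_x\colon H|_\cs\to\Map(P,-)|_\cs$. The restrictions $G_{\cs'}\to G_\cs$, for $\cs'\supseteq\cs$, form a filter on $G_\cs$ in the homotopy category of $\cc$.

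Since $H$ preserves limits, $H(G_\cs)\simeq\Nat(H|_\cs,H|_\cs)$. Let $h$ correspond to the identity. Then evaluation at $h$,
\[ \epsilon\colon\Map(G_\cs,Z)\to H(Z), \]
is a retraction of the universal transformation $\theta_1$, naturally in $Z\in\cs$. Suppose that $\cs'$ contains both $\cs$ and $G_\cs$, and let $t\colon P\to G_{\cs'}$ have image $u\colon P\to G_\cs$. By naturality, precomposition with $\theta_t(h)$ is $\theta_t\epsilon$. Composing with $\theta_1$ shows that $\theta_t(h)\simeq u$. Hence
\begin{equation}\label{eq:retraction}
u^*\simeq\theta_t\epsilon\colon\Map(G_\cs,Z)\to\Map(P,Z)\qquad\text{for }Z\in\cs .
\end{equation}

\begin{proposition}\label{prop:unstable}
Assume \textup{(SC)}. For each object $P$ and set of objects $\cz$ there is a regular $\kappa$ with the following property. For every small $\cs\supseteq\cz$, each persistent $x\colon P\to G_\cs$ factors through some $x_\infty\colon Q\to G_\cs$, where $Q$ is $\kappa$-compact and $\theta_{x_\infty}$ is an equivalence on $\cz$.
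\end{proposition}

\begin{proof}
Let $\cc$ be $\mu$-presentable. Choose a strongly compact $\kappa>\mu+|\cz|$ such that $P$ is $\kappa$-compact, and such that $H(Z)$ and $\Map(C,Z)$ are $\kappa$-small for all $Z\in\cz$ and all $\mu$-compact $C$. The last condition then holds for all $\kappa$-compact $C$, since these are retracts of $\kappa$-small colimits of $\mu$-compact objects and $\kappa$ is inaccessible.

For $f\colon P\to Z$, let $\Phi(x,f)$ be the homotopy fibre of $\theta_x\colon H(Z)\to\Map(P,Z)$ over $f$. Call a factorisation $x\simeq x'w$ through an object $P'$ \emph{good} if, for all $Z\in\cz$, $f'\colon P'\to Z$ and $n\geq0$, every composite
\[ S^{n-1}\to\Phi(x',f')\to\Phi(x,f'w) \]
extends over the disc $D^n$. We claim that $x$ has a good factorisation with $P'$ $\kappa$-compact and $x'$ persistent. Up to equivalence there is only a set of factorisations through $\kappa$-compact objects. So by Lemma~\ref{lem:filter} it is enough, given $r\colon G_{\cs'}\to G_\cs$, to find a good one for which $x'$ factors through $r$.

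Lift $x$ to $G_{\cs''}$, where $\cs''$ contains $\cs'$ and $G_{\cs'}$, and let $u\colon P\to G_{\cs'}$ be the image of the lift. The factorisation $x\simeq ru$ is good. Indeed, by \eqref{eq:retraction} for $\cs'\subseteq\cs''$, the map $\Phi(r,f')\to\Phi(x,f'u)$ factors through a homotopy fibre of the equivalence $\epsilon\theta_r$.

Write $G_{\cs'}$ as a $\kappa$-directed colimit of $\kappa$-compact objects $P_j$ under $P$, with induced morphisms $x_j\colon P_j\to G_\cs$. For $Z\in\cz$ and $n\geq0$, let
\[ B(x)=\Map(P,Z)\times_{\Map(P,Z)^{S^{n-1}}}H(Z)^{S^{n-1}} \]
be the space of pairs $(f,\alpha)$ with $\alpha\colon S^{n-1}\to\Phi(x,f)$. Then $B(r)\simeq\lim_jB(x_j)$. Over a pair for which $\alpha$ does not extend to $D^n$, the fibre of $B(r)\to B(x)$ is empty. By Lemma~\ref{lem:nonempty}, so is the fibre of $B(x_j)\to B(x)$ for all sufficiently large $j$. There are fewer than $\kappa$ choices of $Z$, $n$ and a component of $B(x)$, so one $j$ serves for all of them. The factorisation through this $P_j$ is good, which proves the claim.

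Iterating gives a sequence $P=P_0\to P_1\to\cdots$ of $\kappa$-compact objects over $G_\cs$, each step of which is good. Its colimit $x_\infty\colon Q\to G_\cs$ has $\kappa$-compact domain. For $f\colon Q\to Z$, the space $\Phi(x_\infty,f)$ is the homotopy limit of a tower of non-empty spaces whose transition maps are constant on $\pi_0$ and trivial on all homotopy groups. It is contractible by the Milnor sequences. Thus $\theta_{x_\infty}$ is an equivalence at $Z$.
\end{proof}

\begin{theorem}\label{thm:unstable}
Assume \textup{(SC)}, and let $\cc$ be a presentable $\infty$-category with a cogenerating set $\cy$. A functor $U$ from $\cc$ to a locally small $\infty$-category has a left adjoint if and only if it preserves limits.
\end{theorem}

\begin{proof}
Suppose that $U$ preserves limits. We must represent each functor $H=\Map(A,U-)$. Apply Proposition~\ref{prop:unstable} with $\cz=\cy$ and $P$ initial, for all $\cs\supseteq\cy$. Since $\kappa$ does not depend on $\cs$, Lemma~\ref{lem:filter} yields a persistent $x\colon Q\to G_\cy$ with $\theta_x$ an equivalence.

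Let $\cs\supseteq\cy$ be small. By Lemma~\ref{lem:filter}, applied to the set of lifts of $x$ to $G_\cs$, there is a persistent lift $x_\cs$. Proposition~\ref{prop:unstable}, now with $\cz=\cs$, factors $x_\cs$ as $Q\to Q'\to G_\cs$, where the second morphism induces an equivalence $H|_\cs\simeq\Map(Q',-)|_\cs$. The first morphism is then inverted by $\Map(-,Y)$ for each $Y\in\cy$, so is an equivalence. Thus $H|_\cs\simeq\Map(Q,-)|_\cs$.

If $\cs$ contains $Q$, the Yoneda lemma shows that some $q\in\pi_0H(Q)$ induces a transformation $\Map(Q,-)\to H$ which is an equivalence on $\cs$. Some one $q$ must therefore induce an equivalence everywhere. Otherwise we could choose for each $q$ an object at which it fails, and let $\cs$ contain all these objects.
\end{proof}

\section{Examples and applications}\label{sect:applications}

For Example~\ref{ex:compact}, Theorem~\ref{thm:main} gives back the theorem of Neeman \cite{NeemanDual}. We now go through the other examples.

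\subsection{Derived categories}

Let $\ca$ be any Grothendieck category. Example~\ref{ex:derived} gives the following, with no set-theoretic assumption and no condition on products in $\ca$.
\begin{itemize}
\item Every product-preserving homological functor $D(\ca)\to\Ab$ is representable, and every product-preserving exact functor out of $D(\ca)$ has a left adjoint.
\item Every object of $D(\ca)$ can be built from injective objects of $\ca$ using shifts, cones and products.
\end{itemize}
By Example~\ref{ex:homology}, the first statement also holds for any presentable stable $\infty$-category with an accessible non-degenerate t-structure compatible with filtered colimits, since the heart is then a Grothendieck category \cite[1.3.5.23]{HA}. Hypercomplete sheaves of spectra on a small site are one instance. It holds as well for the category $D_{\mathrm{qc}}(X)$ of any algebraic stack $X$, which is well generated but need not be compactly generated \cite{HNR}. Here one takes for $E$ the zeroth cohomology sheaf.

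\subsection{Localisations of spectra}

For any spectrum $E$, Example~\ref{ex:local} gives the following, again with no set-theoretic assumption.
\begin{itemize}
\item The $E$-local category satisfies covariant Brown representability.
\item The $E$-local spectra form the colocalising subcategory generated by $IE$.
\end{itemize}
If $E$ is a ring spectrum, then $IE$ is an $E$-module. So each $E$-local spectrum is built from $E$-modules by products and fibres, whether or not its Adams resolution converges.

Finite spectra have a countable skeleton, so Theorem~\ref{thm:cogenerator}(b) applies to every quotient of spectra by a set of objects. Recall from \cite{Hovey} that the \emph{cohomological Bousfield class} of $Y$ consists of the spectra $X$ with $Y^*X=0$.

\begin{corollary}\label{cor:spectra}
Assume \textup{(SC)}, and let $\ck$ be a localising subcategory of spectra generated by a set. Then $\ck^\perp$ satisfies covariant Brown representability, and there is a spectrum $Y$ such that $\ck^\perp=\Coloc(\{Y\})$ and $\ck$ is the cohomological Bousfield class of $Y$.

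If Vop\v enka's principle holds, then every localising subcategory of spectra is a cohomological Bousfield class, and every colocalising subcategory is generated by one object.
\end{corollary}

\begin{proof}
Let $Y$ be a cogenerator of $\ck^\perp$, as given by Theorem~\ref{thm:cogenerator}. It generates $\ck^\perp$ as a colocalising subcategory by Proposition~\ref{prop:testable} and Theorem~\ref{thm:building}. Also $Y^*X=0$ if and only if $LX=0$.

Vop\v enka's principle implies (SC) \cite{Kanamori}. By \cite{CGR}, it also implies that every localising subcategory $\ck$ of spectra is generated by a set, and that every colocalising subcategory has the form $\ck^\perp$.
\end{proof}

The same proof applies to the derived category of any ring of cardinality less than $\aleph_\omega$.

\subsection{Presentable stable $\infty$-categories}

Let $\cc$ be an $\aleph_{n+1}$-presentable stable $\infty$-category, and $\cc_0$ its subcategory of $\aleph_{n+1}$-compact objects. The exact functors from $\cc_0^{\mathrm{op}}$ to spectra form the compactly generated stable $\infty$-category $\operatorname{Ind}(\cc_0)$, and $\cc$ is the subcategory of those which preserve products of size $\aleph_n$. Writing $j$ for the Yoneda embedding, this subcategory is the right orthogonal of the cones of the comparison maps $\coprod j(C_i)\to j(\coprod C_i)$ for families of that size. These cones are $\aleph_{n+1}$-compact. So Theorem~\ref{thm:cogenerator}(a) gives the following under (SC).
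\begin{itemize}
\item For $n<\omega$, each $\aleph_n$-presentable stable $\infty$-category has a cogenerator, and its homotopy category satisfies covariant Brown representability.
\item Each limit-preserving functor from it to a presentable $\infty$-category is a right adjoint, and so is automatically accessible.
\end{itemize}

\subsection{Shrink-adjoints}

We end in the enriched setting of \cite{BLV}, taking for $\cv$ the complexes of vector spaces over a field $k$. A \emph{left shrink-adjoint} to a dg-functor $U\colon\cb\to\cc$ consists of morphisms $C\to UC'$, one for each $C\in\cc$, such that every induced map $\cb(C',B)\to\cc(C,UB)$ is the dual of a strong deformation retract. By \cite[Theorem~7.7]{BLV}, if $\cb$ has powers and cofibrantly-weighted limits and $U$ preserves them, then such an adjoint exists provided that the underlying functor of $U$ satisfies the solution set condition.

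Let $\ca$ be a $k$-linear Grothendieck category, and $\cb$ the dg-category of K-injective complexes of injectives. These are the fibrant objects for the injective model structure on $\Ch(\ca)$, which is $\cv$-enriched. So $\cb$ has all cofibrantly-weighted limits, among them products and powers.

\begin{corollary}
Every dg-functor $U\colon\cb\to\cc$ which preserves cofibrantly-weighted limits has a left shrink-adjoint.
\end{corollary}

\begin{proof}
Fix $C\in\cc$ and put $F=\cc(C,U-)$. We need a solution set for the functor $Z^0F$ of $0$-cycles. The functor $H^0F$ on $H^0\cb\simeq D(\ca)$ is homological and preserves products, so by Theorem~\ref{thm:main} it is represented by some $q\in Z^0F(Q)$.

The injective objects of the Grothendieck category $\Ch(\ca)$ are the contractible objects of $\cb$. Using injective copresentations, the restriction of $Z^0F$ to these extends to a limit-preserving functor on $\Ch(\ca)$. By Freyd's special adjoint functor theorem this is representable. Embedding the representing object in an injective $J$, we obtain $e\in Z^0F(J)$ such that each element of $Z^0F(J')$ with $J'$ injective has the form $F(g)(e)$.

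Now let $z\in Z^0F(B)$. Then $z-F(f)(q)$ is a boundary for some $f\colon Q\to B$. Since dg-functors preserve mapping cones, this boundary is the image of a cycle in $F(J')$, where $J'\to B$ is the projection from the shifted cone of $1_B$. As $J'$ is contractible, $z=F(f)(q)+F(g)(e)$ for some $g\colon J\to B$. Thus the single element $(q,e)\in Z^0F(Q\oplus J)$ is a solution set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJS} L. Alonso Tarr\'io, A. Jerem\'ias L\'opez and M. J. Souto Salorio, Localization in categories of complexes and unbounded resolutions, \emph{Canad. J. Math.} 52 (2000), 225--247.

\bibitem{BLV} J. Bourke, S. Lack and L. Vok\v r\'inek, Adjoint functor theorems for homotopically enriched categories, arXiv:2006.07843.

\bibitem{Bousfield} A. K. Bousfield, The localization of spectra with respect to homology, \emph{Topology} 18 (1979), 257--281.

\bibitem{CGR} C. Casacuberta, J. J. Guti\'errez and J. Rosick\'y, Are all localizing subcategories of stable homotopy categories coreflective?, \emph{Adv. Math.} 252 (2014), 158--184.

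\bibitem{Christensen} J. D. Christensen, Ideals in triangulated categories: phantoms, ghosts and skeleta, \emph{Adv. Math.} 136 (1998), 284--339.

\bibitem{CS} M. Cort\'es-Izurdiaga and J. \v Saroch, The cotorsion pair generated by the Gorenstein projective modules and $\lambda$-pure-injective modules, preprint, 2021.

\bibitem{DD} E. Dror and W. G. Dwyer, A long homology localization tower, \emph{Comment. Math. Helv.} 52 (1977), 185--210.

\bibitem{HNR} J. Hall, A. Neeman and D. Rydh, One positive and two negative results for derived categories of algebraic stacks, \emph{J. Inst. Math. Jussieu} 18 (2019), 1087--1111.

\bibitem{Hovey} M. Hovey, Cohomological Bousfield classes, \emph{J. Pure Appl. Algebra} 103 (1995), 45--59.

\bibitem{Kanamori} A. Kanamori, \emph{The Higher Infinite}, second edition, Springer, 2003.

\bibitem{KrauseSmashing} H. Krause, Smashing subcategories and the telescope conjecture---an algebraic approach, \emph{Invent. Math.} 139 (2000), 99--133.

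\bibitem{KrauseBrown} H. Krause, A Brown representability theorem via coherent functors, \emph{Topology} 41 (2002), 853--861.

\bibitem{KrauseLoc} H. Krause, Localization theory for triangulated categories, in \emph{Triangulated Categories}, London Math. Soc. Lecture Note Ser. 375, 2010, 161--235.

\bibitem{HTT} J. Lurie, \emph{Higher Topos Theory}, Ann. of Math. Stud. 170, Princeton University Press, 2009.

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{CWM} S. Mac Lane, \emph{Categories for the Working Mathematician}, second edition, Springer, 1998.

\bibitem{Modoi13} G. C. Modoi, The dual of Brown representability for homotopy categories of complexes, arXiv:1207.2113.

\bibitem{Modoi15} G. C. Modoi, Constructing cogenerators in triangulated categories and Brown representability, arXiv:1402.7211.

\bibitem{Modoi16} G. C. Modoi, The dual of Brown representability for some derived categories, \emph{Ark. Mat.} 54 (2016), 485--498.

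\bibitem{MS} G. C. Modoi and J. \v S\v tov\'i\v cek, Brown representability often fails for homotopy categories of complexes, arXiv:1012.4109.

\bibitem{MR} F. Muro and O. Ravent\'os, Transfinite Adams representability, \emph{Adv. Math.} 292 (2016), 111--180.

\bibitem{NeemanDual} A. Neeman, Brown representability for the dual, \emph{Invent. Math.} 133 (1998), 97--105.

\bibitem{NeemanBook} A. Neeman, \emph{Triangulated Categories}, Ann. of Math. Stud. 148, Princeton University Press, 2001.

\bibitem{NRS} H. K. Nguyen, G. Raptis and C. Schrade, Adjoint functor theorems for $\infty$-categories, \emph{J. London Math. Soc.} 101 (2020), 659--681.

\bibitem{Simson} D. Simson, On pure global dimension of locally finitely presented Grothendieck categories, \emph{Fund. Math.} 96 (1977), 91--116.

\end{thebibliography}
\end{document}
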